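\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hm}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bfseries Purity of thin branch sets and the Church--Hemmingsen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a purity theorem for quasiregular maps in every dimension $n\ge3$. There is $\varepsilon=\varepsilon(n,K)>0$ with the following property. If the branch set of a $K$-quasiregular map has Hausdorff dimension less than $n-2+\varepsilon$, then near every point of a dense open subset of the branch set the map is the orbit map of a finite group. This group is cyclic or is $\SL_2(\F_q)$ for a prime $5\le q\le n$. In dimensions three and four it is cyclic, and the subset is an $(n-2)$-manifold. In dimension three we reach the same conclusion for every continuous open discrete map whose branch set has locally finite length. In particular, the Church--Hemmingsen conjecture holds for both classes of maps.
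\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$, $n\ge3$. By a branched covering we mean a continuous open discrete map $f:\Omega\to\R^n$, and $B_f$ is the closed set on which $f$ fails to be a local homeomorphism. Nonconstant quasiregular maps are branched coverings \cite{Ri}. We write $\dim$ for topological dimension, $\dim_H$ for Hausdorff dimension and $\Hm^s$ for Hausdorff measure.

The Chernavskii--V\"ais\"al\"a theorem \cite{Va} gives $\dim B_f\le n-2$. For a piecewise linear map much more is true. Along a dense open subset of $B_f$, it is the quotient by a cyclic group of rotations about an $(n-2)$-dimensional axis. A basic problem is to decide how much of this purity survives in general.

\begin{question}\label{que}
Must a nonempty branch set have topological dimension $n-2$? What form does a branched covering take at a typical branch point?
\end{question}

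The conjecture of Church and Hemmingsen \cite{CH} is that the first answer is yes for $n=3$. It is recorded as open, even for quasiregular maps, in \cite{AP,KLT1}; see also Heinonen's survey \cite{He}. For $n\ge5$ the answer is no. Suspending the universal covering of the Poincar\'e homology sphere at least twice gives a regular branched covering between spheres, with group $\SL_2(\F_5)$ and a branch set of codimension four \cite{CT}.

The known positive results assume smoothness, tameness or a restriction on the monodromy. Church \cite{Ch} treated sufficiently smooth maps. A map whose branch image lies in an $(n-2)$-plane is locally a winding map \cite{CH,MRV}, and Luisto and Prywes \cite{LP} treated polyhedral branch images; see also \cite{MS}. Aaltonen and Pankka \cite{AP} showed that the local monodromy is perfect wherever the branch image has dimension less than $n-2$. They deduced the conjecture for local multiplicity at most three. A bound on the size of $B_f$ does not put a map under any of these hypotheses. For example, a Cantor set of finite length in $\R^3$ can be wild.

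Our starting point is Zhong's recent work \cite{Zh} on Vuorinen's question about proper maps of the ball with compact branch set, which continues \cite{KLT2}. There the source is simply connected at infinity. This makes the covering regular at infinity, and periodic group cohomology then restricts its deck group. We carry out the same program at a typical branch point. The difficulty is that the complement of the branch set is no longer simply connected, so regularity needs a different proof.

\subsection{Main results and proof strategy}

Call $x\in B_f$ \emph{generic} if the local index $i(\cdot,f)$ is constant on $B_f$ near $x$. The generic points form a dense open subset $B_f^\circ$ of $B_f$ (Lemma~\ref{generic}). We say that $f$ is \emph{regular at $x\in B_f^\circ$ with group $G$} if, on all small normal neighborhoods of $x$, it is the orbit map of an effective action of the finite group $G$. The action then fixes $B_f$ pointwise and is free elsewhere.

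\begin{maintheorem}\label{thm1}
For $n\ge3$ and $K\ge1$ there is $\varepsilon=\varepsilon(n,K)>0$ with the following property. Let $f:\Omega\to\R^n$ be a nonconstant $K$-quasiregular map and let $x\in B_f^\circ$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] The map $f$ is regular at $x$ with cyclic group. Near $x$, the set $B_f$ is a mod $p$ cohomology manifold of dimension $n-2$ for every prime $p$ dividing $i(x,f)$.
\item[(ii)] The map $f$ is regular at $x$ with group $\SL_2(\F_q)$, where $q$ is prime and $5\le q\le n$.
\item[(iii)] $\Hm^{n-2+\varepsilon}(B_f\cap D)>0$ for every neighborhood $D$ of $x$.
\end{enumerate}
\end{maintheorem}

Thus the generic branch points are classified whenever $\dim_HB_f<n-2+\varepsilon$, and in particular when $B_f$ has the expected Hausdorff dimension $n-2$. In dimension three we can dispense with the distortion inequality.

\begin{maintheorem}\label{thm2}
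Let $\Omega\subset\R^3$, and let $f:\Omega\to\R^3$ be a continuous open discrete map whose branch set has locally finite length. Then $f$ is regular with cyclic group at every point of $B_f^\circ$, and $B_f^\circ$ is a one-manifold. In particular, $B_f$ is empty or has topological dimension one.
\end{maintheorem}

\emph{The proof of Theorem~\ref{thm1} is a blow-up argument.} We record the places and scales at which the covering fails to be regular as a subset of the upper half-space. This set blocks the discs spanning a certain loop. If its $(n-2)$-dimensional packing sums are bounded, the Besicovitch--Federer theorem yields a tangent map for which the whole failure is carried by an $(n-2)$-plane. The Galois closure of that map is again $\R^n$, and Smith theory makes it cyclic, which is a contradiction. So the packing sums are unbounded, and compactness converts this into a definite gain in dimension.

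\emph{The proof of Theorem~\ref{thm2} uses three-manifold topology instead.} A typical plane meets $B_f$ at points surrounded by small twice-punctured spheres. We show that a circle about such a point has trivial monodromy on all sheets at once. Every small loop is a product of conjugates of these circles.

\begin{remark}
We do not settle the Church--Hemmingsen conjecture for larger branch sets. The number $\varepsilon$ comes from compactness and is not explicit. The double suspension is the topological model for (ii), but we do not determine which groups in (ii) occur for quasiregular maps.
\end{remark}

\subsection{Relation of the methods to earlier work}

Section~\ref{sec:period} adapts the limiting Cartan--Leray spectral sequence of \cite{Zh} from an end to a branch point. Smith theory \cite{Bo} is a classical tool for regular branched coverings. As is noted in \cite{AP}, it does not apply directly to irregular ones, because the Galois closure need not be a cohomology manifold. Passing to a suitable tangent map removes this obstacle.

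The translated grids in Section~\ref{sec:flat} come from Federer and Fleming \cite{FF}, and Lemma~\ref{gmt} is a homotopical relative of the rectifiability theorems for flat chains \cite{Wh}. The principle that a uniform lack of flatness raises Hausdorff dimension is familiar from Bishop and Jones \cite{BJ}. The absence of torsion in the fundamental groups of domains in $\R^3$ was applied to branched coverings in \cite{KLT2}.

\section{Total ramification and monodromy}

We use the following facts from \cite{CH,Va} and \cite[Chapter~I]{Ri}. After a reflection if necessary, all local indices are positive. A proper branched covering of degree $d$ satisfies
\begin{equation}\label{deg}
\sum_{x\in f^{-1}(y)}i(x,f)=d .
\end{equation}
For small $s$, the component $U(x,s)$ of $f^{-1}B(f(x),s)$ containing $x$ is mapped properly onto that ball with degree $i(x,f)$. These \emph{normal neighborhoods} shrink to $x$.

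The sets $B_f$, $f(B_f)$ and $f^{-1}f(B_f)$ have dimension at most $n-2$. If $E$ is closed in a domain $D$ and $\dim E\le n-2$, then $D\setminus E$ is connected and dense in $D$. Applying this to small balls shows that $\pi_1(D\setminus E)\to\pi_1(D)$ is onto.

\subsection{Generic points and active loops}

\begin{definition}
A proper branched covering $f:U\to V$ of degree $d\ge2$ between domains of $\R^n$ is \emph{totally ramified} if $B_f\ne\varnothing$ and $i(x,f)=d$ for all $x\in B_f$.
\end{definition}

\begin{lemma}\label{generic}
The set $B_f^\circ$ is open and dense in $B_f$. The restriction of $f$ to a small normal neighborhood of a generic point is totally ramified.
\end{lemma}

\begin{proof}
Only density needs an argument. In an open set meeting $B_f$, take a branch point $x$ of least index. By \eqref{deg}, no index in a small normal neighborhood of $x$ exceeds $i(x,f)$. Hence $x$ is generic.
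\end{proof}

Let $f:U\to V$ be totally ramified. By \eqref{deg}, each branch point is an entire fiber. So $f$ maps $B_f$ homeomorphically onto a closed subset of $V$, and
\[
f:U\setminus B_f\longrightarrow V\setminus f(B_f)
\]
is a connected $d$-sheeted covering. We call $f$ \emph{regular} if this covering is regular. Its pullback along itself is the covering
\[
W_f=\{(z,z')\in(U\setminus B_f)^2:f(z)=f(z')\}\longrightarrow U\setminus B_f,\qquad (z,z')\longmapsto z.
\]

\begin{definition}
A loop $\gamma$ in $U\setminus B_f$ is \emph{active} if some lift of $f\circ\gamma$ is not closed, or equivalently if $W_f$ is nontrivial along $\gamma$.
\end{definition}

The inactive loops form a normal subgroup of $\pi_1(U\setminus B_f)$, and $f$ is regular exactly when no loop is active.

\begin{lemma}\label{deck}
Let $h:U\to V$ be a proper branched covering and put $\Sigma=h(B_h)$. Every deck transformation over $V\setminus\Sigma$ extends to a sense-preserving homeomorphism $g$ of $U$ with $h\circ g=h$.
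\end{lemma}

\begin{proof}
For $y\in\Sigma$ and small $s$, the set $h^{-1}B(y,s)$ is the disjoint union of the $U(x,s)$ with $x\in h^{-1}(y)$. Each stays connected when $h^{-1}(\Sigma)$ is deleted, so a deck transformation permutes the resulting sets. Their diameters tend to zero with $s$. Hence the transformation and its inverse extend continuously. They preserve orientation because $h$ does.
\end{proof}

A regular totally ramified map is therefore the orbit map of its deck group, which fixes $B_f$ and acts freely elsewhere. Small normal neighborhoods of a branch point are full preimages, so the same group acts on each of them.

\subsection{Monodromy carried by a plane}

Smith theory \cite[Chapters~III and~V]{Bo} says that the fixed set of a homeomorphism of prime order $p$ of a manifold is a mod $p$ cohomology manifold. On $\R^n$ it is also mod $p$ acyclic, and hence connected. A proper closed subset of a connected cohomology $k$-manifold has $H_c^k=0$, and a second countable cohomology manifold of dimension at most two is a manifold \cite[Section~V.16]{Bd}.

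\begin{lemma}\label{cyclic}
Let $h:\R^n\to\R^n$ be a branched covering, and let $G$ be a finite group of homeomorphisms $g$ with $h\circ g=h$. If $G$ fixes an $(n-2)$-plane $L$ pointwise, then $G$ is cyclic.
\end{lemma}

\begin{proof}
Let $g\in G$ have prime order $p$ and fixed set $E$. The set $E\setminus B_h$ is open and closed in the connected dense set $\R^n\setminus B_h$, so it is empty. Thus $E$ is a connected mod $p$ cohomology manifold of dimension at most $n-2$. Its closed subset $L$ has $H_c^{n-2}(L;\F_p)\ne0$, so $E=L$.

It follows that $G$ acts freely on $\R^n\setminus L\simeq S^1$. The quotient is an aspherical manifold, so its fundamental group is torsion free. This group contains $\Z$ with finite index and is therefore infinite cyclic. It maps onto $G$.
\end{proof}

\begin{proposition}\label{plane}
Let $F:\R^n\to\R^n$ be totally ramified and let $L$ be an $(n-2)$-plane. Suppose that every loop in $\R^n\setminus(B_F\cup L)$ having linking number zero with $L$ is inactive. Then $F$ is regular.
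\end{proposition}

\begin{proof}
Let $M$ be the monodromy group of $F$, a transitive permutation group of a fiber. Let $H$ be the stabilizer of a base point outside $B_F\cup L$. The group $\pi_1(\R^n\setminus(B_F\cup L))$ maps onto $H$, and the linking number maps it onto $\Z$. By hypothesis the first map factors through the second. Hence $H\cong\Z/m\Z$ for some $m\ge1$.

Suppose that $m>1$. Then $L\subset B_F$, since otherwise a small circle linking $L$ once would be inactive. Let $w:\R^n\to\R^n$ be the $m$-fold winding map about $L$, and put $h=F\circ w$. Over $\R^n\setminus F(B_F)$, the map $h$ is the connected covering corresponding to the kernel of the monodromy. It is regular with deck group $M$, and $M$ acts on $\R^n$ by Lemma~\ref{deck}.

Each point of $L$ is an entire fiber of $h$, so $M$ fixes $L$. By Lemma~\ref{cyclic}, $M$ is cyclic. A transitive abelian permutation group has trivial stabilizers, contrary to $m>1$. So $H=1$ and $F$ is regular.
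\end{proof}

\section{Regular branch points and periodicity}\label{sec:period}

\begin{proposition}\label{groups}
Let $f:U\to V$ be totally ramified and regular with group $G$, and let $x\in B_f$. For each prime $p$ dividing $|G|$, the set $B_f$ is near $x$ a mod $p$ cohomology manifold of some dimension $n-k_p$, where $2\le k_p\le n-1$. Moreover:
\begin{enumerate}
\item[(a)] If $G$ has a quotient of order $p$, then $k_p=2$, and $D\setminus B_f$ is not simply connected for any sufficiently small ball $D$ about $x$.
\item[(b)] If $G$ is perfect, then $G\cong\SL_2(\F_q)$ for a prime $5\le q\le n$.
\item[(c)] If $n=3$, then $G$ is cyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $B=B_f$ and $k=k_p$. The set $B$ is the fixed set of an element of order $p$, so it is a mod $p$ cohomology manifold. We have $k\ge2$ because $\dim B\le n-2$. If $k=n$, then $x$ is isolated in $B$, and a punctured ball has a nontrivial connected covering. This is impossible for $n\ge3$.

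Use coefficients in $\F_p$. For an open neighborhood $D$ of $x$, Alexander duality identifies $H^i(D,D\setminus B)$ with the Borel--Moore group $H_{n-i}(D\cap B)$. In the limit over $D$ we obtain the local homology of $B$ at $x$. Hence
\begin{equation}\label{link}
\varinjlim_D H^*(D\setminus B)\cong H^*(S^{k-1}).
\end{equation}
The group $G$ acts trivially here, since it preserves orientation and fixes $B$. As $f(B)$ is homeomorphic to $B$, the same formula holds for $f(B)\subset V$ at $f(x)$.

Take the direct limit, as $s\to0$, of the Cartan--Leray spectral sequences of the coverings $U(x,s)\setminus B\to B(f(x),s)\setminus f(B)$. Direct limits are exact and commute with the cohomology of a finite group. By \eqref{link} the limit has two rows, and gives an exact sequence
\[
\cdots\to H^{i-k}(G)\to H^i(G)\to H^i(S^{k-1})\to H^{i-k+1}(G)\to H^{i+1}(G)\to\cdots .
\]
Consequently
\begin{equation}\label{period}
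H^i(G)=0\quad(0<i<k-1),\qquad H^i(G)\cong H^{i+k}(G)\quad(i\ge1).
\end{equation}
For a subgroup of $G$ the quotients are still $n$-manifolds, so the second assertion holds for all large $i$. This excludes $(\Z/p\Z)^2$, whose $i$th cohomology has dimension $i+1$. Since $p$ was arbitrary, $G$ has periodic cohomology \cite[Section~VI.9]{Br}.

In (a) we have $H^1(G)\ne0$, so $k=2$ by \eqref{period}. Then \eqref{link} gives $H^1(D\setminus B)\ne0$ for all small $D$.

For (b) we use Suzuki's theorem \cite{Su}. A nonsolvable group with periodic cohomology has a subgroup of index at most two which is the direct product of a metacyclic group and $\SL_2(\F_q)$, with $q\ge5$ prime. A perfect one is therefore $\SL_2(\F_q)$. Its Sylow $q$-subgroup has order $q$, and the normalizer acts on it through the squares in $\F_q^\times$. Thus $H^i(G;\F_q)\ne0$ exactly when $i\equiv0$ or $-1\pmod{q-1}$; compare \cite{Sw}. By \eqref{period}, $q-1$ divides $k_q$, and so $q\le n$.

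In (c) we have $k_p=2$, so $B$ is a one-manifold near $x$. Then \eqref{link} and \eqref{period} hold with integral coefficients and $k=2$. By periodicity, $H^{2j}(G;\Z)\cong\Z/|G|\Z$ for some $j\ge1$. Hence $H^2(G;\Z)=\operatorname{Hom}(G,\mathbb Q/\Z)$ is cyclic of order $|G|$, and $G$ is cyclic.
\end{proof}

\section{Limits and twisted scales}

A map is $K$-quasiregular if its inner and outer dilatations are at most $K$ \cite{Ri}. Fix $n$, $K$ and $d\ge2$. Let $\T$ be the class of totally ramified $K$-quasiregular maps $f:U\to V$ of degree $d$. Let $\T_G\subset\T$ consist of the regular ones with deck group isomorphic to $G$.

\subsection{Compactness}

\begin{lemma}\label{compact}
Let $f_j:U_j\to V_j$ belong to $\T$. Suppose that each compact set lies in $U_j$ for large $j$, and that $\dist(0,B_{f_j})$ is bounded. After postcomposition with similarities, a subsequence converges locally uniformly to a map $F:\R^n\to\R^n$ in $\T$. Along this subsequence:
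\begin{enumerate}
\item[(a)] $\dist(\cdot,B_{f_j})\to\dist(\cdot,B_F)$ locally uniformly;
\item[(b)] over each compact $C\subset\R^n\setminus B_F$, the coverings $W_{f_j}$ and $W_F$ are isomorphic for large $j$;
\item[(c)] if all $f_j$ lie in $\T_G$, then so does $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_j(r)=\max_{|z|\le r}|f_j(z)|$, and normalize so that $f_j(0)=0$ and $M_j(1)=1$. Suppose that $B(0,5r)\subset U_j$. Since $f_j$ is open, there is a path from $B(0,3r)$ to $\partial B(0,4r)$ on which $|f_j|>M_j(2r)$. The curves in $B(0,5r)$ joining this path to $\overline B(0,r)$ have modulus at least $c(n)>0$. The $K_O$-inequality \cite[Section~II.2]{Ri} gives
\[
c(n)\le Kd\,\omega_{n-1}\Bigl(\log\frac{M_j(2r)}{M_j(r)}\Bigr)^{1-n}.
\]
The sequence is therefore locally bounded. A subsequence converges to a nonconstant $K$-quasiregular map $F$ \cite[Sections~III.1 and~VI.8]{Ri}.

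If $y_j\to F(x)$ and $\delta>0$ is small, homotopy invariance of degree gives
\begin{equation}\label{hurwitz}
\sum_{z\in B(x,\delta)\cap f_j^{-1}(y_j)}i(z,f_j)=i(x,F)\qquad\text{for large }j.
\end{equation}
So the indices in each fiber of $F$ sum to at most $d$, and every limit of branch points of the $f_j$ has index $d$.

Conversely, let $x\in B_F$ and consider the small normal neighborhoods $U(x,s)$ for $F$. For large $j$, the component of $f_j^{-1}B(F(x),s/2)$ containing $U(x,s/4)$ is compactly contained in $U(x,s)$. It is mapped properly onto a ball with degree at least two, so it meets $B_{f_j}$. This proves (a), and shows that $i(\cdot,F)=d$ on the nonempty set $B_F$.

An entire quasiregular map of finite multiplicity extends continuously to $\infty$ \cite[Section~III.2]{Ri}. The extension is an open map of the sphere, hence onto, so it fixes $\infty$. Thus $F$ is proper and $F\in\T$.

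For $z\in C$, the $d$ points of $F^{-1}F(z)$ stay in a compact set and are uniformly separated. By \eqref{hurwitz} and compactness, each lies within $o(1)$ of a point of $f_j^{-1}f_j(z)$, uniformly in $z$. The latter fiber has only $d$ points. Matching nearest points proves (b).

In (c), part (b) shows that $F$ has no active loop. Take $C$ connected and containing a neighborhood of a fiber $F^{-1}F(z)$. Each deck transformation $g$ of $F$ is then within $o(1)$ on $C$ of a unique deck transformation $g_j$ of $f_j$. Evaluating at $z$ gives $(gg')_j=g_jg'_j$ for large $j$, so the deck groups are isomorphic.
\end{proof}

\subsection{A covering over the untwisted scales}

For $f:U\to V$ in $\T$, a pair $\xi=(x,r)\in\R^n\times(0,\infty)$ and $\lambda\ge1$, put
\[
O_\lambda(\xi)=\{z\in B(x,\lambda r):\dist(z,B_f)>r/\lambda\}.
\]

\begin{lemma}\label{connect}
There are $1\le\lambda_0\le\lambda_1$, depending only on $n,K,d$, with the following property. If $B(x,\lambda_1r)\subset U$, then $O_{\lambda_0}(\xi)$ is nonempty and lies in a single component $N(\xi)$ of $O_{\lambda_1}(\xi)$.
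\end{lemma}

\begin{proof}
We may take $\xi=(0,1)$. If no $\lambda_0$ ensures nonemptiness, there are $f_j$ with $B(0,j)\subset U_j$ and $O_j(\xi)=\varnothing$. Then $\dist(0,B_{f_j})$ is bounded, and Lemma~\ref{compact} gives a limit $F$. Any point outside $B_F$ lies in $O_j(\xi)$ for large $j$, a contradiction.

Fix $\lambda_0$. If there is no $\lambda_1$, there are $f_j$ with $B(0,j)\subset U_j$ and points $z_j,z_j'\in O_{\lambda_0}(\xi)$ which cannot be joined in $O_j(\xi)$. Again $\dist(0,B_{f_j})$ is bounded, as otherwise a segment would join them. Pass to limits $F,z,z'$. The points $z,z'$ lie outside $B_F$, so a path joins them in $\R^n\setminus B_F$. A fixed neighborhood of this path lies in $O_j(\xi)$ for large $j$, a contradiction.
\end{proof}

Put $\Lambda=2\lambda_1$. Call $\xi=(x,r)$ \emph{admissible} if $\overline B(x,\Lambda r)\subset U$. An admissible pair is \emph{twisted} if $O_\Lambda(\xi)$ contains an active loop. In that case $B(x,\Lambda r)$ meets $B_f$, since an active loop is not null-homotopic in $U\setminus B_f$. Let $Z_f$ be the set of admissible pairs that are not twisted.

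\begin{lemma}\label{essential}
Let $\gamma$ be an active loop, and let $2\Lambda r<\dist(\gamma,B_f\cup\partial U)$. Then the loop $\gamma\times\{r\}$ lies in $Z_f$ and is not null-homotopic there.
\end{lemma}

\begin{proof}
For $\xi\in Z_f$, let $\mathcal W_\xi$ be the set of the $d$ sections of $W_f$ over $N(\xi)$. The relatively open sets
\[
Z(z)=\{\xi\in Z_f:z\in O_{\lambda_0}(\xi)\},\qquad z\in U\setminus B_f,
\]
cover $Z_f$. On $Z(z)$, evaluation identifies $\mathcal W_\xi$ with the fiber of $W_f$ at $z$. At $\xi\in Z(z)\cap Z(z')$, the transition between two such identifications is transport along a path from $z$ to $z'$ in $N(\xi)$.

If $\xi'$ is close to $\xi$, then both $N(\xi)$ and $N(\xi')$ lie in $O_\Lambda(\xi)$, which contains no active loop. The transitions are therefore locally constant, and they define a covering $\mathcal W\to Z_f$.

For $x$ on $\gamma$, the ball $B(x,2\Lambda r)$ lies in $U\setminus B_f$. Hence $(x,r)\in Z(x)$, and evaluation at $x$ identifies $\mathcal W$ along $\gamma\times\{r\}$ with $W_f$ along $\gamma$. This covering is nontrivial.
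\end{proof}

We record two consequences of Lemma~\ref{compact}(a),(b) for a convergent sequence $f_j\to F$.
\begin{enumerate}
\item[(T1)] A pair twisted for $F$ is twisted for $f_j$ when $j$ is large.
\item[(T2)] If $(x_j,1)$ is twisted for $f_j$ and the $x_j$ are bounded, then for large $j$ the ball $B(x_j,\Lambda)$ contains a loop active for $F$.
\end{enumerate}
For (T2), note that the loops in question eventually lie in one compact subset of $\R^n\setminus B_F$.

\section{Flat points of a thin obstacle}\label{sec:flat}

This section uses only measure theory and elementary homotopy. Fix an open ball $D\subset\R^n$, a number $a\ge1$ and a set $T\subset D\times(0,1]$. Define
\[
P(T)=\sup\sum_i r_i^{\,n-2},
\]
where the supremum is over finite families $(z_i,r_i)\in T$ for which the balls $\overline B(z_i,ar_i)$ are disjoint. For an integer $m\ge a$, let $A_m$ be the set of $x\in D$ for which there are $(z,r)\in T$ with $|z-x|<mr$ and $r$ arbitrarily small. This is a $G_\delta$ set. Put $A=\bigcup_mA_m$.

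Let $Q=[0,1]^2$, and let $u:Q\to D$ be piecewise linear. We say that $T$ \emph{blocks} $u$ if, for some $\delta>0$, the set
\[
Z(u)=\{(t,r)\in Q\times(0,\delta]:(u(t),r)\notin T\}
\]
contains $\partial Q\times(0,\delta]$, and $\partial Q\times\{\delta\}$ is not null-homotopic in $Z(u)$.

\begin{lemma}\label{gmt}
Suppose that $P(T)<\infty$, and that $T$ blocks $g\circ u$ for all rigid motions $g$ close to the identity. Then there are $x\in A$, a linear subspace $L$ of dimension $n-2$, and pairs $(z_j,r_j)\in T$ with $r_j\to0$ and $|z_j-x|/r_j$ bounded, such that:
\begin{enumerate}
\item[(a)] every point of $L$ is a limit of points of $(A-x)/r_j$;
\item[(b)] every compact subset of $\{(z,r):0<ar<\dist(z,L)\}$ is disjoint, for large $j$, from
\[
T_j=\bigl\{\bigl((z-x)/r_j,\ r/r_j\bigr):(z,r)\in T\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\rho>0$, the balls $\overline B(z,mr)$ with $(z,r)\in T$ and $r<\rho$ cover $A_m$. The $5r$-covering lemma gives $\Hm^{n-2}(A_m)\le Cm^{n-2}P(T)<\infty$.

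\emph{Step 1: almost every small translate of the disc meets $A$.} Let $\Gamma_k$ be the union of the edges of the dyadic subsquares of $Q$ of side $2^{-k}$. Fix $0<\eta<1$. Call $k$ \emph{good} for $v\in\R^n$ if $T$ misses $(u(\Gamma_k)+v)\times(0,\eta2^{-k}]$.

By the $5r$-covering lemma, the centers of the pairs in $T$ with $r\le\eta2^{-k}$ are covered by balls $\overline B(z_i,5ar_i)$ with $r_i\le\eta2^{-k}$ and $\sum r_i^{n-2}\le P(T)$. The $5ar_i$-neighborhood of $u(\Gamma_k)$ has volume at most $C2^kr_i^{n-1}$, where $C$ depends only on $n,a,u$. So the vectors $v$ for which $k$ is not good lie in a set of measure at most
\[
C2^k\sum_ir_i^{n-1}\le C\eta P(T).
\]
By Fatou's lemma, every $v$ outside a set of measure at most $C\eta P(T)$ has infinitely many good $k$.

Take such a $v$, small enough that $T$ blocks $u+v$. For a large good $k$, call a dyadic square $S$ of side $2^{-k}$ \emph{essential} if $\partial S\times\{r\}$ is not null-homotopic in $Z(u+v)$ for $r\le\eta2^{-k}$. This does not depend on $r$. In any finer grid, the boundary of a square is a product of conjugates of the boundaries of its subsquares. Starting from $Q$, we therefore find a nested sequence of essential squares, one for each large good $k$.

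An essential square $S$ contains a point $t$ with $(u(t)+v,\eta2^{-k})\in T$, since otherwise $S\times\{\eta2^{-k}\}$ would be a null-homotopy. So $u+v$ maps the common point of the nested squares into $A$. Letting $\eta\to0$ completes Step~1. The same argument applies to $g\circ u$ for every rotation $g$ close to the identity.

\emph{Step 2: $A$ has a rectifiable piece.} Suppose that every $A_m$ is purely $(n-2)$-unrectifiable. By the Besicovitch--Federer theorem \cite[Theorem~18.1]{Mt}, the projection of $A$ to almost every $(n-2)$-dimensional subspace is null. The set $u(Q)$ lies in finitely many affine two-planes. Hence, for almost every rotation $g$, the set $gu(Q)+v$ misses $A$ for almost every $v$. This contradicts Step~1.

There are consequently a $C^1$ submanifold $M$ of dimension $n-2$ and a compact set $R\subset M\cap A$ with $\Hm^{n-2}(R)>0$ \cite[Theorem~15.21]{Mt}.

\emph{Step 3: the rest of $T$ disappears in the blow-up.} For $m\ge a$, let $R_m$ consist of the $x\in R$ for which there are $(z,r)\in T$ with
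\[
|z-x|<mr,\qquad \overline B(z,ar)\cap R=\varnothing,
\]
and $r$ arbitrarily small. Suppose that $\Hm^{n-2}(R_m)>0$, so that $R_m$ has positive Hausdorff content. Apply the $5r$-covering lemma to the balls $\overline B(z,mr)$. For every $\rho>0$ it gives finitely many of these pairs with $r_i<\rho$, with disjoint balls $\overline B(z_i,ar_i)$, and with $\sum r_i^{n-2}\ge c$. Here $c>0$ does not depend on $\rho$.

These balls lie within $(m+a)\rho$ of $R$ and at positive distance from it. Repeating with successively smaller $\rho$ gives infinitely many mutually disjoint families, contrary to $P(T)<\infty$. So every $R_m$ is null.

Choose a density point $x$ of $R$ in $M$ which lies in $R\setminus\bigcup_mR_m$, and let $L=T_xM$. The pairs $(z_j,r_j)$ exist because $x\in A$, and density gives (a). On bounded sets, $(R-x)/r_j$ lies within $o(1)$ of $L$. A failure of (b) would therefore put $x$ in some $R_m$.
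\end{proof}

\section{Purity for quasiregular maps}

We treat two cases together.
\begin{enumerate}
\item[I.] The class of maps is $\T$. An admissible pair is \emph{marked} if it is twisted.
\item[II.] The class of maps is $\T_G$, where $G$ is neither cyclic nor perfect. An admissible pair $(x,r)$ is \emph{marked} if $B(x,\Lambda r)$ meets $B_f$.
\end{enumerate}
In both cases the class is closed under the limits of Lemma~\ref{compact}, the ball $B(x,\Lambda r)$ of a marked pair meets $B_f$, and (T1) holds for marked pairs. We take $a=4\Lambda$ and $D=B(0,2\Lambda)$ in Section~\ref{sec:flat}.

\begin{lemma}\label{infinite}
Let $F:\R^n\to\R^n$ belong to the class. Assume in case~I that $B(0,\Lambda)$ contains an active loop, and in case~II that $D$ meets $B_F$. Let $T$ be the set of marked pairs in $D\times(0,1/4]$. Then $P(T)=\infty$.
\end{lemma}

\begin{proof}
In case~I, choose an active polygonal loop $\gamma$ in $B(0,\Lambda)$, and span it by a piecewise linear disc $u$ in that ball. Small rigid motions of $\gamma$ remain active. By Lemma~\ref{essential}, $T$ blocks all small rigid motions of $u$.

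In case~II, Proposition~\ref{groups}(a) gives a ball $D'\subset D$ and a polygonal loop which is not null-homotopic in $D'\setminus B_F$. Span it by $u$ in $D'$. The set $T$ contains $(B_F\cap D)\times(0,1/4]$, and it contains no pair of small radius centered near the loop. Again $T$ blocks all small rigid motions of $u$.

Suppose that $P(T)<\infty$, and take $x,L,z_j,r_j$ from Lemma~\ref{gmt}. Note that $A\subset B_F$. By Lemma~\ref{compact}, the maps $F_j(z)=F(x+r_jz)$ subconverge, after normalization, to a map $F'$ in the class.

In case~II, Lemma~\ref{gmt}(a) gives $L\subset B_{F'}$. The deck group of $F'$ fixes $L$, so $G$ is cyclic by Lemma~\ref{cyclic}. This is a contradiction.

In case~I, the pairs $((z_j-x)/r_j,1)$ are twisted for $F_j$. By (T2), $F'$ is not regular. Let $\sigma$ be a loop in $\R^n\setminus(B_{F'}\cup L)$ having linking number zero with $L$. It bounds a singular disc $\Delta$ in $\R^n\setminus L$. Fix $r>0$ with
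\[
ar<\dist(\Delta,L),\qquad 3\Lambda r<\dist(\sigma,B_{F'}).
\]
Since $x\in D$, Lemma~\ref{gmt}(b) shows that $\Delta\times\{r\}\subset Z_{F_j}$ for large $j$. By Lemma~\ref{essential}, $\sigma$ is inactive for $F_j$, and hence for $F'$. Proposition~\ref{plane} now says that $F'$ is regular, a contradiction.
\end{proof}

\begin{proposition}\label{growth}
In each case there are $\rho,\varepsilon>0$, depending only on the class, with the following property. If $f:U\to V$ belongs to the class and has a marked pair $(x,r)$ with $B(x,r/\rho)\subset U$, then $\Hm^{n-2+\varepsilon}(B_f)>0$.
\end{proposition}

\begin{proof}
We claim that, for some $0<\rho<1/(4\Lambda)$, every such pair has a finite family of \emph{children}. By this we mean marked pairs $(x_i,r_i)$ such that the balls $\overline B(x_i,ar_i)$ are disjoint and
\begin{equation}\label{children}
|x_i-x|<2\Lambda r,\qquad \rho r\le r_i\le r/4,\qquad \sum_ir_i^{n-2}\ge2r^{n-2}.
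\end{equation}
Otherwise there are counterexamples $f_j$ with $\rho=1/j$ and $(x,r)=(0,1)$. Pass to a limit $F$. It satisfies the hypothesis of Lemma~\ref{infinite}, by (T2) in case~I and by Lemma~\ref{compact}(a) in case~II. So $F$ has a finite family of marked pairs in $D\times(0,1/4]$ with disjoint balls and $\sum r_i^{n-2}\ge2$. For large $j$ these pairs are marked for $f_j$ and have $r_i\ge1/j$. This contradiction proves the claim.

By \eqref{children}, $\overline B(x_i,ar_i)\subset B(x,ar)$ and $B(x_i,r_i/\rho)\subset B(x,r/\rho)$. We can therefore iterate. The balls $\overline B(x',ar')$ of the descendants $(x',r')$ form a nested construction. Each meets $B_f$, so the limit set $E$ lies in $B_f$.

Define $\varepsilon$ by $\rho^\varepsilon=1/2$, and put $s=n-2+\varepsilon$. Then \eqref{children} gives $\sum r_i^s\ge r^s$. Give the first ball mass $r^s$, and divide the mass of each ball among its children in proportion to $r_i^s$. The resulting measure $\mu$ on $E$ gives mass at most $(r')^s$ to the ball of each descendant $(x',r')$.

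For $t<r$, consider the first descendant on each branch with $r'\le t$. Their balls are disjoint and cover $E$, and they have $r'\ge\rho t$. A ball of radius $t$ meets a bounded number of them, so it has mass at most $Ct^s$. Hence $\Hm^s(E)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Restrict $f$ to a small normal neighborhood of $x$, on which it is totally ramified of degree $d=i(x,f)$. We first bound $d$. A nonempty branch set satisfies $\Hm^{n-2}(f(B_f))>0$ \cite{MRV}. Martio \cite[6.8]{Ma} proved that a compact set $E\subset B_f$ with $\Hm^{n-2}(f(E))>0$ satisfies
\[
\inf_{z\in E}i(z,f)\le K\Bigl(\frac n{n-2}\Bigr)^{n-1}\le9K;
\]
see also \cite[Section~III.5]{Ri}. Thus $d\le9K$, and only finitely many classes $\T$ and $\T_G$ are relevant. Let $\varepsilon$ be the least of the corresponding numbers in Proposition~\ref{growth}.

Assume that (iii) fails, and shrink the normal neighborhood $U$ so that $\Hm^{n-2+\varepsilon}(B_f\cap U)=0$. Let $D_0$ be a ball about $x$ compactly contained in $U$. Suppose that $D_0$ contains an active loop, and span it by a singular disc $\Delta$ in $D_0$. For small $r$, all pairs in $\Delta\times\{r\}$ are admissible. By Lemma~\ref{essential}, one of them is twisted. Taking $r$ small enough contradicts Proposition~\ref{growth} in case~I.

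So $D_0$ contains no active loop, and $f$ is regular on each normal neighborhood of $x$ inside $D_0$. Let $G$ be its group. By Proposition~\ref{growth} in case~II, applied to $(x,r)$ with $r$ small, $G$ is cyclic or perfect. Parts (a) and (b) of Proposition~\ref{groups} give (i) and (ii), respectively.
\end{proof}

\section{The three-dimensional topological case}

No distortion inequality is assumed in this section.

\subsection{Loops that can be moved to infinity}

We use four theorems of three-manifold topology.
\begin{enumerate}
\item The fundamental group of a domain in $\R^3$ is torsion free \cite{Pa}.
\item In the fundamental group of an orientable three-manifold, if $\mu$ has infinite order and $\mu^m$ is conjugate to $\mu^l$, then $|m|=|l|$ \cite{Sh}.
\item A three-manifold with finitely generated fundamental group has a compact core, that is, a compact submanifold whose inclusion induces an isomorphism on $\pi_1$ \cite{Sc}.
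\item A compact orientable irreducible three-manifold with nonempty boundary is Seifert fibered if its fundamental group has an infinite cyclic normal subgroup \cite[Chapter~VI]{Ja}.
\end{enumerate}
We also use a consequence of transversality. If two loops on opposite sides of a separating surface are freely homotopic, then they are freely homotopic to a loop on the surface. Indeed, the preimage of the surface under a transverse homotopy contains a circle separating the two ends of the annulus.

\begin{lemma}\label{roots}
Let $Y$ be a domain in $\R^3$, and let $1\ne\mu\in\pi_1(Y)$ be represented by the boundary of a proper map $S^1\times[0,\infty)\to Y$. If $c\in\pi_1(Y)$ satisfies $c\mu^mc^{-1}=\mu^l$ with $m\ne0$, then $c\mu c^{-1}=\mu^{\pm1}$.
\end{lemma}

\begin{proof}
Put $J=\langle\mu,c\rangle$. It is torsion free, and $l=\pm m$, so $\langle\mu^m\rangle$ is an infinite cyclic normal subgroup. In particular, $J$ is not a nontrivial free product.

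Let $N$ be a compact core of the covering of $Y$ with group $J$. The proper map lifts to this covering and eventually leaves $N$. Hence $\mu$ is conjugate in $J$ to a loop in $\partial N$. Cap off the boundary spheres of $N$ and discard simply connected summands. We obtain an irreducible manifold with group $J$ whose boundary still carries $\mu$. It is Seifert fibered.

If it is a solid torus, then $J$ is abelian and we are done. Otherwise let $h$ be the class of a regular fiber. If $\mu\in\langle h\rangle$, then $\langle\mu\rangle$ is normal and we are again done.

In the remaining case, $\mu$ projects to a nonzero power of a boundary curve of the base orbifold, which has infinite order. The orbifold group is a free product of cyclic groups and now has an infinite cyclic normal subgroup. It is therefore $\Z$ or $\Z/2\Z*\Z/2\Z$. The base is an annulus, a M\"obius band, or a disc with two cone points of order two. In each case the boundary subgroup $\Z^2$ has index at most two in $J$, so it contains both $c\mu c^{-1}$ and $\mu^{l/m}$. These elements have the same $m$th power, and so they are equal.
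\end{proof}

\subsection{Punctures of a typical plane}

Let $f:U\to V$ be totally ramified with $n=3$. Put $B=B_f$, and suppose that $\Hm^1(B)<\infty$. Choose any orthogonal coordinates, and write $\Pi_t=\R^2\times\{t\}$. Call a round cylinder $C=\Delta\times[t_0,t_1]\subset U$ \emph{clean} if its side misses $B$ and each of its two end discs meets $B$ in exactly one point. Then $\partial C\setminus B$ is an open annulus.

\begin{lemma}\label{clean}
For almost every $t$, the set $\Pi_t\cap B$ is finite, and each of its points is interior to arbitrarily small clean cylinders.
\end{lemma}

\begin{proof}
Finiteness for almost every $t$ follows from Eilenberg's inequality \cite[Theorem~7.7]{Mt}. For a closed disc $\Delta\subset\R^2$ with rational center and radius, let $E_\Delta$ be the set of $t$ for which $\Delta\times\{t\}$ lies in $U$ and meets $B$ exactly once. All but countably many points of any subset of $\R$ are accumulation points of it from both sides. Discard the exceptional points of every $E_\Delta$.

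Let $t$ be a remaining level with $\Pi_t\cap B$ finite, and let $x\in\Pi_t\cap B$. Choose a small rational disc $\Delta$ such that $\Delta\times\{t\}$ meets $B$ only at its interior point $x$. The circles $\partial\Delta\times\{t'\}$ miss $B$ for $t'$ near $t$. Now take $t_0<t<t_1$ in $E_\Delta$ close to $t$.
\end{proof}

\begin{lemma}\label{puncture}
For $t$ as in Lemma~\ref{clean} and $x\in\Pi_t\cap B$, every small circle about $x$ in $\Pi_t$ is inactive.
\end{lemma}

\begin{proof}
Put $X=U\setminus B$ and $Y=V\setminus f(B)$. Use $f$ to regard $\Gamma'=\pi_1(X)$ as a subgroup of finite index in $\Gamma=\pi_1(Y)$. Let $\mu\in\Gamma'$ be the class of the circle. We must show that $g\mu g^{-1}\in\Gamma'$ for every $g\in\Gamma$, and we may assume that $\mu\ne1$.

Shrinking the circle to $x$ within $\Pi_t$ and applying $f$ gives a proper map $S^1\times[0,\infty)\to Y$ which converges to $f(x)$. Choose $m\ge1$ with $g\mu^mg^{-1}\in\Gamma'$. Up to free homotopy in $X$, this element is a closed lift $\sigma$ of the image of the circle traversed $m$ times. Lift the shrinking homotopy starting from $\sigma$. The lifted loops converge to $x$, because $f$ is proper and $f^{-1}f(x)=\{x\}$.

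Take a clean cylinder $C$ about $x$ so small that it misses $\sigma$ and that $C\cap\Pi_t$ lies inside the circle. The lifted homotopy starts outside $C$ and ends inside it. So $\sigma$ is freely homotopic in $X$ to a loop in the annulus $\partial C\setminus B$. The core $\partial C\cap\Pi_t$ of this annulus is freely homotopic in $X$ to $\mu^{\pm1}$.

There are therefore $g'\in\Gamma'$ and $l\in\Z$ such that $c=g'g$ satisfies $c\mu^mc^{-1}=\mu^l$. By Lemma~\ref{roots},
\[
g\mu g^{-1}=(g')^{-1}\mu^{\pm1}g'\in\Gamma'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $x\in B_f^\circ$. Restrict $f$ to a normal neighborhood $U$ on which it is totally ramified and $B=B_f\cap U$ has finite length. Let $D_0$ be a ball about $x$ compactly contained in $U$.

Let $\gamma$ be a polygonal loop in $D_0\setminus B$, and span it by a cone of nondegenerate triangles in $D_0$. Translate the cone by a small vector $v$. Since $\Hm^2(B)=0$, for almost every $v$ all edges miss $B$. For almost every $v$, the plane of each triangle also satisfies the conclusion of Lemma~\ref{clean}. Thus $\gamma$ is homotopic to a finite product of conjugates of the circles in Lemma~\ref{puncture}, and so it is inactive.

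It follows that $f$ is regular at $x$. By Proposition~\ref{groups}, its group is cyclic and $B_f$ is near $x$ a one-dimensional cohomology manifold, hence a one-manifold. Lemma~\ref{generic} gives the last assertion.
\end{proof}

\section{Quasiregular consequences}

Let $\varepsilon=\varepsilon(n,K)$ be as in Theorem~\ref{thm1}.

\begin{corollary}\label{cor1}
Let $f:\Omega\to\R^n$ be a nonconstant $K$-quasiregular map with $\dim_HB_f<n-2+\varepsilon$.
\begin{enumerate}
\item[(a)] If $n=3$ or $n=4$, then the dense open subset $B_f^\circ$ of $B_f$ is a topological $(n-2)$-manifold, along which $f$ is regular with cyclic group.
\item[(b)] If $B_f\ne\varnothing$ and $\dim B_f<n-2$, then $n\ge5$, alternative \textup{(ii)} holds at every generic point, and every branch point has index at least $120$.
\end{enumerate}
\end{corollary}

\begin{proof}
The hypothesis excludes (iii). For $n\le4$ alternative (ii) cannot occur, and cohomology manifolds of dimension one or two are manifolds. This proves (a).

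Alternative (i) forces $\dim B_f=n-2$, so in (b) only (ii) remains. The group $\SL_2(\F_q)$ has order $q(q^2-1)\ge120$. Generic points are dense in $B_f$, and the index is upper semicontinuous by \eqref{deg}.
\end{proof}

We finish by returning to Vuorinen's question. Compactness of the branch set can be replaced by a bound on its size near the boundary.

\begin{corollary}
Let $n\ge3$, and let $f:B^n\to f(B^n)\subset\R^n$ be a proper nonconstant $K$-quasiregular map of the unit ball. Suppose that, for some compact $C\subset B^n$,
\[
\dim(B_f\setminus C)<n-2\qquad\text{and}\qquad\dim_H(B_f\setminus C)<n-2+\varepsilon.
\]
If $n\le4$ or $\deg f<120$, then $f$ is a quasiconformal homeomorphism onto its image.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor1}(b) on each component of $B^n\setminus C$. It gives $B_f\subset C$, so $B_f$ is compact. A proper quasiregular map of the ball with compact branch set is injective, by \cite{KLT2} for $n=3$ and by \cite{Zh} for $n\ge4$.
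\end{proof}

\end{document}
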